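\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*),leftmargin=1.3cm}
\def\HH{\mathbb{H}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\stab{\mathcal{S}}
\def\<{\langle}
\def\>{\rangle}
\def\0{\mathbf{0}}
\def\eps{\varepsilon}
\def\sS{\mathsf{s}}
\def\sO{\mathsf{o}}
\def\sF{\mathsf{f}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Concentration and oscillation in critical cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
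\subjclass[2020]{Primary 60K35; Secondary 60C05}

\begin{document}

\begin{abstract}
We study the time $\tau$ at which the origin is infected by a critical monotone cellular automaton on $\Z^2$, started from a random set of density $p$. Bollob\'as, Smith and Uzzell proved that $\log\tau=p^{-\Theta(1)}$. Bollob\'as, Duminil-Copin, Morris and Smith improved this to $\log\tau=\Theta(\phi(p))$, where $\phi(p)$ is either $p^{-\alpha}$ or $p^{-\alpha}(\log 1/p)^2$.

We prove a law of large numbers for every critical update family: there is a deterministic function $\lambda$, bounded away from zero and infinity, such that $\log\tau=(\lambda(p)+o(1))\phi(p)$ with high probability. Such a law was known for certain symmetric families and for some individual models, in each case with $\lambda$ constant. We also prove that $\lambda$ cannot be taken to be constant in general, by constructing critical families for which it oscillates by a factor of almost $2$. For these families the critical probability on the torus has no asymptotic constant either.
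\end{abstract}

\maketitle

\section{Introduction}

Bootstrap percolation describes an infection that spreads by a deterministic local rule from a random initial set. It originates in work of Chalupa, Leath and Reich~\cite{CLR}, and was put into the following general form by Bollob\'as, Smith and Uzzell~\cite{BSU}.

\begin{definition}
An \emph{update family} $\U$ is a finite collection of finite non-empty subsets of $\Z^2\setminus\{\0\}$, called \emph{rules}. Given a set $A=A_0\subset\Z^2$ of \emph{infected} sites, let
\[
A_{t+1}:=A_t\cup\{x\in\Z^2: x+X\subset A_t\text{ for some }X\in\U\}.
\]
The \emph{closure} of $A$ is $[A]:=\bigcup_t A_t$, and the \emph{infection time} is $\tau:=\min\{t:\0\in A_t\}$.
\end{definition}

We take $A$ to be \emph{$p$-random}, so that it contains each site independently with probability $p$, and we let $p\to0$. The process may also be run on the torus $\Z_n^2$. The \emph{critical probability} $p_c(\Z_n^2,\U)$ is the least $p$ for which $[A]=\Z_n^2$ with probability at least $1/2$.

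For the two-neighbour model, Aizenman and Lebowitz~\cite{AL} found the order of $\log\tau$, and Holroyd~\cite{Hol} showed that $p\log\tau\to\pi^2/18$ in probability; see~\cite{HT} for finer estimates. Models with logarithmic corrections were analysed by Mountford~\cite{Mount} and by van Enter and Hulshof~\cite{vEH}. The main theorem of~\cite{BSU} states that $\tau=\exp(p^{-\Theta(1)})$ with high probability for every family in the \emph{critical} class, which contains all of these examples. Bollob\'as, Duminil-Copin, Morris and Smith~\cite{BDMS} then determined $\log\tau$ up to a constant factor throughout this class, and raised the problem of obtaining bounds as sharp as Holroyd's for general families.

Such bounds have been proved for some particular models, including an anisotropic model~\cite{DCvE} and the Duarte model~\cite{Duarte}. The widest result that we know of is due to Duminil-Copin and Hartarsky~\cite{DCH}, following a draft of Duminil-Copin and Holroyd. It covers balanced families that are symmetric and satisfy a further condition called voracity. Each of these theorems asserts two things: that $\log\tau$ is asymptotically deterministic, and that it has a limit after normalization. We show that the first assertion holds for all critical families and that the second does not.

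\subsection{Critical families and their difficulties}

For $u\in S^1$, let $\HH_u:=\{x\in\Z^2:\<x,u\><0\}$ and $\ell_u:=\{x\in\Z^2:\<x,u\>=0\}$. The direction $u$ is \emph{stable} if no rule is contained in $\HH_u$. The set $\stab$ of stable directions is a finite union of closed arcs, possibly single points, with rational endpoints~\cite[Theorem~1.10]{BSU}. The family $\U$ is \emph{critical} if every open semicircle meets $\stab$, and some open semicircle meets $\stab$ in a finite set. The next definition is from~\cite{BDMS}.

\begin{definition}
The \emph{difficulty} $\alpha(u)$ is $0$ if $u\notin\stab$, and is $\infty$ if $u$ is a non-isolated point of $\stab$. If $u$ is an isolated point of $\stab$, then $\alpha(u)$ is the least size of a set $Z$ such that $[\HH_u\cup Z]\cap\ell_u$ is infinite. The difficulty of a critical family is
\[
\alpha:=\min_C\max_{u\in C}\alpha(u),
\]
where $C$ ranges over open semicircles. The family is \emph{balanced} if $\alpha(u)\leq\alpha$ throughout some closed semicircle, and \emph{unbalanced} otherwise.
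\end{definition}

We have $1\leq\alpha<\infty$ for every critical family. Set
\[
\phi(p):=\begin{cases}p^{-\alpha}&\text{if $\U$ is balanced,}\\ p^{-\alpha}(\log 1/p)^2&\text{if $\U$ is unbalanced.}\end{cases}
\]

\begin{theorem}[Bollob\'as, Duminil-Copin, Morris and Smith~\cite{BDMS}]\label{th:BDMS}
For every critical update family there are constants $c,C>0$ such that $c\phi(p)\leq\log\tau\leq C\phi(p)$ with high probability as $p\to0$.
\end{theorem}

\subsection{Results}

For $0<\eps<1$, define
\[
T_\eps=T_\eps(p):=\min\{t:\P_p(\tau\leq t)\geq\eps\}\qquad\text{and}\qquad\lambda(p):=\frac{\log T_{1/2}(p)}{\phi(p)}.
\]
By Theorem~\ref{th:BDMS}, $\lambda(p)$ is bounded away from zero and infinity as $p\to0$. Our first theorem narrows the range of $\log\tau$ from a constant factor to a factor of $1+o(1)$.

\begin{theorem}\label{th:conc}
Let $\U$ be a critical update family and let $\delta>0$. Then, with high probability as $p\to0$,
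\[
\exp\big((\lambda(p)-\delta)\phi(p)\big)\leq\tau\leq\exp\big((\lambda(p)+\delta)\phi(p)\big).
\]
If $\U$ is unbalanced, then this holds for every $\delta=\delta(p)$ such that $\delta\log(1/p)\to\infty$.
\end{theorem}

Theorem~\ref{th:conc} does not evaluate $\lambda(p)$, and one would like to replace it by a constant. Our second theorem shows that this is impossible.

\begin{theorem}\label{th:osc}
For every $\delta>0$ there is an unbalanced critical update family $\U$ with $\alpha=1$ such that
\[
\limsup_{p\to0}\lambda(p)\geq(2-\delta)\liminf_{p\to0}\lambda(p)
\]
and
\[
\limsup_{n\to\infty}\frac{p_c(\Z_n^2,\U)\log n}{(\log\log n)^2}\geq(2-\delta)\liminf_{n\to\infty}\frac{p_c(\Z_n^2,\U)\log n}{(\log\log n)^2}.
\]
\end{theorem}

All four quantities are positive and finite by~\cite{BDMS}, so for $\delta<1$ neither limit exists. Thus Holroyd's theorem has no extension, with a constant, to all critical families. Our families have the same stable set and the same difficulties as the Duarte model, for which the second limit exists and equals $1/8$~\cite{Duarte}. These data determine the order of $\log\tau$, but they do not determine whether there is a sharp constant.

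\begin{remark}
Balogh and Bollob\'as~\cite{BB} used the Friedgut--Kalai theorem~\cite{FK} to show that, for given $n$, percolation becomes likely within a short interval of values of $p$. That sense of the phrase `sharp threshold' is consistent with Theorem~\ref{th:osc}. It also differs from Theorem~\ref{th:conc}, in which $p$ is given and the scale varies, and in which the event concerns a single site.
\end{remark}

\subsection{Organization of the paper}

Section~\ref{se:sketch} describes the main ideas and fixes notation. In Section~\ref{se:limits} we study local limits of the infected set, and in Section~\ref{se:growth} we collect what we need about droplets. These are combined in Section~\ref{se:conc} to prove Theorem~\ref{th:conc}. The family of Theorem~\ref{th:osc} is built in Section~\ref{se:family}, and its infection time is bounded from below in Section~\ref{se:lower} and from above in Section~\ref{se:upper}. Section~\ref{se:open} contains some questions.

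\section{Main ideas of the proofs}\label{se:sketch}

\subsection{Concentration}

Suppose that the infected set has density $\eps$ at time $T$. We must show that it has density close to $1$ at time $T^{1+o(1)}$. For a general family we do not know how the infection arose, and it need not have come from a completely infected droplet: it might, for instance, be confined to a sublattice. We therefore use $A_T$ only as a supply of infected sites with which to build a new droplet.

By Harris's inequality, a droplet of diameter $L$ can be built with probability $\eps^{O(L)}$. This is enough for unbalanced families. For balanced families we need $e^{-o(L)}$, and obtaining this is the main step. We pass to a weak limit of $A_T$ and show that the densities of parallel strips are comparable. We then use positive correlations to find long blocks of infected sites on almost all lines.

\subsection{Oscillation}

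In our example a droplet grows to the right with the help of single sites. To grow upwards it needs a \emph{token} of $k$ sites next to a signal called an \emph{alarm}. A certain pattern of $a\gg k$ sites inside the droplet starts a Turing machine, which raises the alarm if it meets enough infected sites while it is `listening'. The machine listens on some scales and not on others. According as $1/p$ is a scale of the first or the second kind, alarms have density about $p^a$ or $p^{2a}$. This changes the height of a critical droplet by a factor of about $2$.

The difficulty is that the process has two states and is translation invariant. Encoded computations can be superposed, and the sites of one droplet can be read as alarms by another. The lower bound has to show that none of this helps.

Computation has been embedded in update families before. Hartarsky and Mezei~\cite{HM} proved that finding $\alpha$ is NP-hard. The idea of encoding a Turing machine is due to Balister, Bollob\'as, Morris and Smith, who report in~\cite{BBMS} that the exponent of $p_c$ is uncomputable for supercritical families and for certain classes of critical families in three or more dimensions. That result does not concern critical families in the plane.

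\subsection{Definitions and conventions}

Constants may depend on $\U$ but not on $p$, and $c,C>0$ may change from line to line. We write $\kappa$ for an integer such that every rule lies in $[-\kappa,\kappa]^2$. An \emph{update} is the infection of one site by one rule. Harris's inequality~\cite{Harris} states that two increasing events, or two decreasing events, are positively correlated under $\P_p$.

The following lemma is a form of the covering argument of~\cite{BSU}.

\begin{lemma}\label{le:finite}
Let $\U$ be critical and let $Z\subset\Z^2$ be finite. Then the process started from $Z$ stops after $O(1+\diam(Z)^2)$ steps, and every line contains $O(|Z|)$ sites of $[Z]$.
\end{lemma}

\begin{proof}
Every open semicircle meets $\stab$, so there is a bounded convex polygon $Q$ whose outer normals are all stable. The sites of any copy $x+\rho Q$ form a closed set, which gives the first assertion.

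Two intersecting copies, of scales $\rho$ and $\rho'$, lie in a copy of scale $\rho+\rho'$: take their Minkowski sum with a common point as origin. Cover each site of $Z$ by a copy of scale $1$, and repeatedly replace two copies within distance $3\kappa$ by a copy of scale $\rho+\rho'+O(1)$ containing both. When this stops, no translate of a rule meets two copies, so the union of the copies is closed. Their scales sum to $O(|Z|)$.
\end{proof}

\section{The structure of local limits}\label{se:limits}

In this section $\U$ is critical and $\eps\in(0,1)$ is fixed. Let $\mu$ be a weak limit, in the product topology, of the laws of $A_{T_\eps}$ along a sequence $p\to0$. We write $B$ for the random subset of $\Z^2$. Our aim is the following result.

\begin{theorem}\label{th:blocks}
Let $u$ be a rational direction, let $K\geq1$ and let $\delta>0$. There exist $n$ and $c>0$ with the following property. Given any $m$ segments, each consisting of $n$ consecutive sites of a line parallel to $\ell_u$, the $\mu$-probability that each of them contains $K$ consecutive sites of $B$ is at least $ce^{-\delta m}$.
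\end{theorem}

After applying an element of $GL_2(\Z)$, we may assume that $\ell_u$ is horizontal. We may also assume that $\kappa$ and $K$ are powers of $2$.

An event is \emph{local} if it depends on finitely many sites. Under any finite measure, an increasing Borel event can be approximated by increasing local events. Indeed, it is approximated from inside by compact sets, the up-closure of a compact set is compact, and a compact increasing set is a decreasing intersection of increasing local events. Inequalities between probabilities of increasing events therefore need only be checked for local events.

For finite $F\subset\Z^2$, let $\partial F:=(F+[-\kappa,\kappa]^2)\setminus F$. We use three properties of $\mu$.
\begin{enumerate}[label=(M\arabic*)]
\item $\mu$ is translation invariant, and $\mu(\0\in B)\geq\eps$.
\item Increasing events are positively correlated under $\mu$.
\item Almost surely, $B\cap F\subset[B\cap\partial F]$ for every finite $F$.
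\end{enumerate}
The first is clear, and the second follows from Harris's inequality. For each $F$, the event in (M3) is local, and it holds for $A_{T_\eps}$ whenever $A\cap F=\emptyset$.

Let $\rho_j$ be the upper density of $B$ in the row $\Z\times\{j\}$. Our first lemma says that a sparse strip forces every row to be sparse.

\begin{lemma}\label{le:strips}
There is a constant $C$ such that $\sup_j\rho_j\leq C(\rho_0+\dots+\rho_{\kappa-1})$ holds $\mu$-almost surely.
\end{lemma}

\begin{proof}
Put $\sigma_i:=\rho_i+\dots+\rho_{i+\kappa-1}$. Let $i+\kappa\leq j<i'$, and let $F$ be the set of sites of $[-n,n]\times[i+\kappa,i'-1]$. As $n\to\infty$,
\[
|B\cap\partial F|\leq2n(\sigma_i+\sigma_{i'})+o(n).
\]
Hence $\rho_j=O(\sigma_i+\sigma_{i'})$, by (M3) and Lemma~\ref{le:finite}. The sequence $(\sigma_i)$ is stationary, so by Poincar\'e recurrence its lower limits as $i\to\infty$ and as $i\to-\infty$ are almost surely at most $\sigma_0$.
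\end{proof}

For an event $E$, write $E+z:=\{B:B-z\in E\}$. Let $\Gamma_1:=\Z\times\{0\}$ and $\Gamma_2:=\Z^2$. For $r\in\{1,2\}$, let $d_r(E)$ be the upper density of $\{z\in\Gamma_r:B\in E+z\}$ along centred boxes. This is a $\Gamma_r$-invariant function of $B$, and it is increasing if $E$ is. Under a translation invariant measure, the ergodic theorem shows that it is almost surely a limit, and equals the conditional probability of $E$ given the $\Gamma_r$-invariant events.

Say that a translation invariant measure $\nu$ is \emph{self-correlated} if
\begin{equation}\label{eq:self}
\nu\big(E\cap(E+z)\big)\geq\nu(E)^2
\end{equation}
for all $z\in\Z^2$ and all increasing $E$. Taking complements gives \eqref{eq:self} for decreasing $E$ as well.

\begin{lemma}\label{le:square}
Let $\nu$ be self-correlated, let $r\in\{1,2\}$ and let $z\in\Gamma_r$. Let $E$ and $G$ be both increasing or both decreasing, where $G$ is $\Gamma_r$-invariant and $\nu(G)>0$. Then
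\[
\esssup_G\,d_r\big(E\cap(E+z)\big)\geq\Big(\esssup_G\,d_r(E)\Big)^2.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:self} to the event $G\cap(E+z_1)\cap\dots\cap(E+z_m)$. Average over $z_1,\dots,z_m$ in a centred box of $\Gamma_r$, use Jensen's inequality on the right-hand side, and let the box grow. We obtain
\[
\int_G d_r\big(E\cap(E+z)\big)^m\,d\nu\geq\Big(\int_G d_r(E)^m\,d\nu\Big)^2.
\]
Now take $m$th roots and let $m\to\infty$.
\end{proof}

The set $B$ may be empty with positive probability, so we pass to the densest part of $\mu$.

\begin{lemma}\label{le:top}
There is a self-correlated probability measure $\mu^+$ such that $\mu^+(E)$ is the $\mu$-essential supremum of $d_2(E)$, for every increasing local event $E$. Moreover, $\mu^+(E)\geq\mu(E\mid G)$ whenever $E$ is increasing and $G$ is a translation invariant event with $\mu(G)>0$.
\end{lemma}

\begin{proof}
List the increasing local events as $E_1,E_2,\dots$, and let $s_i$ be the essential supremum of $d_2(E_i)$. The invariant event
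\[
G_l:=\bigcap_{i\leq l}\big\{d_2(E_i)>s_i-1/l\big\}
\]
has positive probability by (M2), and $\mu(E_i\mid G_l)\to s_i$ as $l\to\infty$. Let $\mu^+$ be a weak limit point of the measures $\mu(\cdot\mid G_l)$. It is self-correlated by Lemma~\ref{le:square}, applied to $\mu$ with $r=2$ and $G$ the whole space. Finally, $\mu(E_i\mid G)$ is the mean of $d_2(E_i)$ over $G$, so it is at most $s_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:blocks}]
The invariant event $\{\sup_j\rho_j\geq\eps\}$ has positive $\mu$-probability, by (M1). By Lemmas~\ref{le:strips} and~\ref{le:top}, there is therefore $\gamma>0$ such that $\max\{\rho_0,\dots,\rho_{\kappa-1}\}\geq\gamma$ holds $\mu^+$-almost surely. Applying \eqref{eq:self} $\log_2\kappa$ times gives
\[
\mu^+(\rho_0<\gamma)^\kappa\leq\mu^+\big(\rho_0<\gamma,\dots,\rho_{\kappa-1}<\gamma\big)=0.
\]
Thus $\rho_0\geq\gamma$ holds $\mu^+$-almost surely.

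Next we find blocks in row $0$. For an increasing local event $E$, let $\theta(E)$ be the $\mu^+$-essential infimum of $d_1(E)$. Let $z\in\Gamma_1$ and $E':=E\cap(E+z)$. We claim that
\begin{equation}\label{eq:theta}
\theta(E')\geq\theta(E)^2.
\end{equation}
Take $\eta>\theta(E')$, and put $G:=\{d_1(E')\leq\eta\}$ and $t:=\essinf_G d_1(E)\geq\theta(E)$. Almost surely on $G$,
\[
d_1\big(E^c\cap(E^c+z)\big)=1-2d_1(E)+d_1(E')\leq1-2t+\eta.
\]
Lemma~\ref{le:square}, applied to $\mu^+$ and the decreasing events $E^c$ and $G$, gives $1-2t+\eta\geq(1-t)^2$. Hence $\eta\geq t^2$, which proves \eqref{eq:theta}.

Starting from $E=\{\0\in B\}$ and iterating \eqref{eq:theta}, we see that $\mu^+$-almost surely the blocks of $K$ consecutive sites of $B$ have density at least $\gamma^K$ in row $0$. Given $\beta>0$, we can therefore choose a segment of this row, of length $n$ say, such that the event $H$ that it contains a block satisfies $\mu^+(H)>1-\beta$.

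We now return to $\mu$. By Lemma~\ref{le:top}, the invariant event $G':=\{d_2(H)>1-\beta\}$ has positive $\mu$-probability. Given $G'$, each translate of $H$ fails with probability at most $\beta$. So, among $m$ given translates, at most $2\beta m$ fail with probability at least $\mu(G')/2$. Fix the most likely set of at most $2\beta m$ failures. The translates outside this set all occur with probability at least
\[
\frac{\mu(G')}{2}\bigg(\sum_{i\leq2\beta m}\binom mi\bigg)^{-1}.
\]
By (M1) and (M2), requiring the others to occur too costs a factor of at worst $\eps^{2\beta Km}$. The theorem follows on taking $\beta$ small.
\end{proof}

\section{The growth of droplets}\label{se:growth}

The methods of this section come from the upper bounds of~\cite{BSU,BDMS}. We give proofs because we need the statements in a particular form. Let $\U$ be critical and put $q:=p^\alpha$.

Call a direction \emph{easy} if $\alpha(u)\leq\alpha$. The other directions form a finite union of closed arcs with rational endpoints. So there is $w\in\Z^2\setminus\{\0\}$ such that $u$ is easy whenever $\<u,w\>>0$ and, if $\U$ is balanced, whenever $\<u,w\>\geq0$. Let $\pm u^*$ be the directions orthogonal to $w$.

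Let $\T$ consist of $\pm u^*$, $\pm w/\|w\|$, and every direction orthogonal to an element of a rule. (The last of these are the quasi-stable directions of~\cite{BSU}.) On an open arc between neighbouring elements of $\T$, the set of rules contained in $\HH_u$ is constant. In particular, both arcs adjacent to an easy element of $\T$ are unstable.

A \emph{droplet} is the set $D$ of sites in a polygon $\{x:\<x,u\>\leq a_u\text{ for all }u\in\T\}$, and its \emph{sides} are those of the polygon. All our droplets have a long side for each $u\in\T$. Changing the $a_u$ by $O(1)$ then changes the side lengths by $O(1)$. Let $D^u$ be obtained from $D$ by raising $a_u$ to the next value taken by $\<\cdot,u\>$ on $\Z^2$. We call $D^u\setminus D$ a \emph{new row}.

\begin{lemma}\label{le:corner}
There is a constant $K$ such that the following holds whenever all sides of $D$ are sufficiently long. Let $u$ and $v$ be neighbours in $\T$, joined by an unstable open arc. If $D$ and $K$ consecutive sites of $D^u\setminus D$ are infected, then the infection spreads along this row to the end adjoining the $v$-side.
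\end{lemma}

\begin{proof}
Some rule $X$ lies in $\HH_{u'}$ for every $u'$ in the arc, so $\<x,u\>\leq0$ and $\<x,v\>\leq0$ for all $x\in X$. Let $z$ be the next site of the row in the direction of the $v$-side. If $K$ is large, the sites of $z+X$ on the line of the row are among the $K$ sites preceding $z$. The other sites of $z+X$ satisfy the $u$- and $v$-constraints of $D$. They satisfy the remaining constraints because $z$ is at least $K$ sites from the other end of the row and all sides are long. So $z$ becomes infected, and we continue.
\end{proof}

A \emph{block} now means $K$ consecutive sites of a line. If $u$ is easy, then a block in $D^u\setminus D$ infects the whole row. The next lemma is the `voracity' principle of~\cite{BDMS}.

\begin{lemma}\label{le:row}
Let $u\in\T$ be easy, and let all sides of $D$ have length at least $m$, where $m$ is sufficiently large. With probability at least $(1-e^{-cmq})^K$, the droplet $D$ and the sites of $A$ within distance $O(1)$ of it together infect $D^u$.
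\end{lemma}

\begin{proof}
It suffices to infect a block in the middle of the new row. If $u$ is unstable, then $D$ does this by itself. Otherwise take $Z\subset\Z^2\setminus\HH_u$ with $|Z|\leq\alpha$ such that $F:=[\HH_u\cup Z]\setminus\HH_u$ meets $\ell_u$ in an infinite set.

Regard $\HH_u$ as permanently infected. As $u$ is stable, $F$ lies in a strip of bounded width along $\ell_u$. Cut the strip into boxes $V_i=V_0+iy$, where $y\in\ell_u$, so long that $Z\subset V_0$ and every update involves at most two consecutive boxes. We may assume that $F\cap\ell_u$ meets $V_i$ for infinitely many $i>0$. For $S\subset V_i$, let $S^{\to}$ be the closure of $S$ under the updates that involve no box with index less than $i$, and define $S^{\gets}$ symmetrically.

For $i\geq0$ we have $F\cap\bigcup_{j\geq i}V_j=(F\cap V_i)^{\to}$. So the pattern of $F$ in $V_i$ determines its pattern in $V_{i+1}$, and these patterns are eventually periodic. Hence $F\cap\ell_u$ contains a progression $\{z_0+ly':l\geq0\}$, where $y'$ is a positive multiple of $y$.

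There are finitely many $S\subset V_0$, so there is $n_0$ such that $S^{\to}\cap V_0$ and $S^{\gets}\cap V_0$ are always produced inside $V_{-n_0}\cup\dots\cup V_{n_0}$. Given $i\geq1$, let $F'$ be the closure of $Z$ under the updates inside $V_{-n_0}\cup\dots\cup V_{i+n_0}$. The set
\[
(F'\cap V_0)^{\gets}\cup\big(F'\cap(V_0\cup\dots\cup V_i)\big)\cup(F'\cap V_i)^{\to}
\]
agrees with $F'$ on $V_0,\dots,V_i$ and is closed, so it contains $F$. Thus $F\cap V_i\subset F'$. It follows that $z_0+ly'$ can be infected using only sites within distance $O(1)$ of the segment joining it to $\0$.

Consequently, for each site $z$ of the middle block, there are $\Omega(m)$ disjoint sets of the form $Z+z-z_0-ly'$, each of which infects $z$ with the help of $D$. One of them lies in $A$ with probability at least $1-e^{-cmq}$. Harris's inequality completes the proof.
\end{proof}

Fix a convex polygon $P$ whose outer normals are exactly the elements of $\T$, placed so that $\0$ lies on its $(-u^*)$-side. Let $h_P(u):=\max_{x\in P}\<x,u\>$, so that $h_P(-u^*)=0$. Replacing $w$ by a multiple, we may assume that
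\begin{equation}\label{eq:w}
h_P(u)+\<u,w\>\leq0\qquad\text{for all $u\in\T$ with $\<u,w\><0$.}
\end{equation}
Let $D(m,j):=(mP+jw)\cap\Z^2$, and let $x_u$ be the midpoint of the $u$-side of $P+w$.

We write $D\rightsquigarrow D'$ for the increasing event that $D'$ is infected by $D$ together with the sites of $A$ within distance $\diam(D\cup D')$ of $D\cup D'$. By Lemma~\ref{le:finite}, this takes time $O(\diam(D\cup D')^2)$.

\begin{lemma}\label{le:steps}
The following hold for all sufficiently large $m$ and all $j\in\Z$.
\begin{enumerate}
\item $D(m,j)\rightsquigarrow D(m,j+1)$ has probability at least $(1-e^{-cmq})^C$.
\item If $\U$ is balanced, then so does $D(m,m)\rightsquigarrow D(m+1,m+1)$. Moreover, there are at most $C$ rows such that $D(m,m)$ and one block in each row infect $D(m+1,m+1)$. Each row has length at least $cm$ and, for some $u\in\T$, is parallel to $\ell_u$ with midpoint within distance $C$ of $mx_u$.
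\item There is a positive integer $J=J(p)\leq p^{-C}$ such that $D(m,j)\rightsquigarrow D(m+1,j+J)$ fails with probability at most $p^{-C}e^{-cmq}+Ce^{-c/p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and (ii), the parameters $a_u$ of the two droplets differ by $O(1)$, and only those with $u$ easy increase; in (ii) this uses \eqref{eq:w}. Raise these parameters one row at a time, and apply Lemmas~\ref{le:corner} and~\ref{le:row} and Harris's inequality.

For (iii) we must also move the $u^*$-side, which we do as in~\cite{vEH,BSU}. Put $I:=\lceil p^{-K-1}\rceil$, and let $D$ be an infected droplet with all sides of length $\Omega(m)$. In each of $I$ rounds, raise $a_u$ by $\<u,w\>$ for every $u$ for which this is positive. This adds $O(I)$ rows in easy directions, and produces the droplet $\tilde D$ swept out by moving the polygon of $D$ through $Iw$. By Lemma~\ref{le:row}, it fails with probability $O(Ie^{-cmq})$.

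Order the new row on the $u^*$-side of $\tilde D$ in the direction of $w$. With probability at least $1-e^{-c/p}$, its first $I$ sites include a block contained in $A$. The arc adjacent to $u^*$ on the side of $w$ is unstable, so this block spreads to the front end of the row. Thus $D^{u^*}+Iw$ becomes infected.

Starting from $D(m,j)$, a constant number $r$ of these operations raises $a_{u^*}$ by at least $h_P(u^*)$. By \eqref{eq:w}, and since $h_P(-u^*)=0$, adding $O(1)$ further rows in easy directions infects $D(m+1,j+rI+1)$.
\end{proof}

\section{Concentration for critical families}\label{se:conc}

Fix $0<\eps<1/2$, and put $m^*:=\lceil p^{-2\alpha-1}\rceil$. Let $T':=T_\eps+\lceil p^{-C_0}\rceil$, where $C_0$ is a large constant, and let
\[
\pi:=\P_p\big(D(m^*,0)\subset A_{T'}\big).
\]
By translation invariance, $D(m^*,0)$ may be replaced here by any $D(m^*,j)$.

\begin{lemma}\label{le:pi}
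For every critical family, $\log(1/\pi)=O(q^{-1}\log(1/p))$, where the constant may depend on $\eps$. If $\U$ is balanced, then $\log(1/\pi)=o(q^{-1})$.
\end{lemma}

\begin{proof}
In both cases we build a droplet from sites of $A_{T_\eps}$, and then let it grow using $A$. Everything takes place in a region of diameter $p^{-O(1)}$, so it is complete by time $T'$. All the events involved are increasing, so we may multiply their probabilities.

Let $L:=\lceil\Lambda q^{-1}\log(1/p)\rceil$, where $\Lambda$ is a large constant. The $O(L)$ sites of $\partial D(L,0)$ all lie in $A_{T_\eps}$ with probability at least $\eps^{O(L)}$. They infect $D(L,0)$: take an unstable direction $u$, and infect the sites $x$ in increasing order of $\<x,u\>$. By Lemma~\ref{le:steps}(iii) and a union bound over $L\leq m<m^*$, this droplet infects a fixed $D(m^*,j)$ with probability $1-o(1)$. This proves the first assertion.

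Now let $\U$ be balanced. By compactness, it suffices to consider a sequence $p\to0$ along which the law of $A_{T_\eps}$ converges to some $\mu$. Let $\Lambda$ be large, let $\delta>0$, and put $L:=\lceil\Lambda/q\rceil$. Choose $n$ so that Theorem~\ref{th:blocks} holds, with this $\delta$ and the $K$ of Lemma~\ref{le:corner}, for every $u\in\T$. Choose $m_0$ large in terms of $n$. For each $m_0\leq m<L$, take the middle $n$ sites of each row in Lemma~\ref{le:steps}(ii). If $A_{T_\eps}$ contains $D(m_0,m_0)$ and a block in each of these segments, then it infects $D(L,L)$.

Divide the segments into groups, each corresponding to one $u\in\T$ and at most $s$ consecutive values of $m$. A group has at most $Cs$ segments. If $s$ is a large enough constant, then by Theorem~\ref{th:blocks} they all contain blocks with $\mu$-probability greater than $e^{-2C\delta s}$. A group has diameter $O(s+n)$, so there are only finitely many groups up to translation. The same bound therefore holds for $A_{T_\eps}$, for every group, once $p$ is small. There are at most $|\T|\lceil L/s\rceil$ groups.

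From $D(L,L)$ we grow to $D(m^*,m^*)$ by the first statement of Lemma~\ref{le:steps}(ii). Altogether,
\[
\pi\geq\eps^{|D(m_0,m_0)|}\cdot e^{-2C\delta|\T|(L+s)}\cdot\prod_{m\geq L}\big(1-e^{-cmq}\big)^C.
\]
Hence $\limsup q\log(1/\pi)=O(\delta\Lambda+e^{-c\Lambda})$, with constants depending only on $\U$. Let $\delta\to0$ and then $\Lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:conc}]
The event $\{D(m^*,j)\subset A_{T'}\}$ depends only on the sites within distance $O(T')$ of $jw$. So there is an integer $S=O(T')$ such that the events with $j=-S,-2S,\dots,-IS$ are independent, where $I:=\lceil1/(p\pi)\rceil$. With high probability one of them occurs.

By Theorem~\ref{th:BDMS} and Lemma~\ref{le:pi}, we have $\log(IS)=O(\phi(p))=o(m^*q)$. So, by Lemma~\ref{le:steps}(i), with high probability $D(m^*,j)\rightsquigarrow D(m^*,j+1)$ for all $-IS\leq j<0$. Each step takes time $p^{-O(1)}$, and $\0\in D(m^*,0)$. Thus, with high probability,
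\[
\tau\leq T_\eps\,\pi^{-1}p^{-C}.
\]
For small $p$, the interval $[T_\eps,T_\eps\pi^{-1}p^{-C}]$ therefore contains $T_{1/2}$, and it contains $\tau$ with probability at least $1-\eps-o(1)$. On this event,
\[
|\log\tau-\log T_{1/2}|\leq\log(1/\pi)+C\log(1/p).
\]
By Lemma~\ref{le:pi}, the right-hand side is $o(\phi(p))$ if $\U$ is balanced, and $O(\phi(p)/\log(1/p))$ if $\U$ is unbalanced. Since $\eps$ was arbitrary, the theorem follows.
\end{proof}

\section{An oscillating family}\label{se:family}

We turn to Theorem~\ref{th:osc}, and discard the notation of Sections~\ref{se:limits}--\ref{se:conc}. Let $k$ be a large integer, and set
\[
a:=k^2,\qquad b:=a^3\qquad\text{and}\qquad m:=20a.
\]
The constant in an expression $O(1/k)$ is absolute. Other constants may depend on $k$.

\subsection{The machine}

Fix a one-tape Turing machine that starts on a blank tape and runs in stages. In stage $j$ it takes a binary counter with $4^j$ digits from zero to overflow, and then prepares the next counter. Its state records the parity of $j$, and it is \emph{listening} when $j$ is odd. Stage $j$ lasts for $2^{(1+o(1))4^j}$ steps. So, if stage $j$ starts at time $t_j$, then $t_{j+1}=t_j^{4+o(1)}$. Let $G$ be the set of times at which the machine is listening.

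Call $p$ \emph{fast} if $p=1/t_j$ with $j$ odd, and \emph{slow} if $p=1/t_j^2$ with $j$ even. For small $p$,
\begin{equation}\label{eq:G}
[1/p,2/p)\cap\Z\subset G\ \text{ if $p$ is fast,}\qquad\big|G\cap[1,p^{-3/2}]\big|\leq p^{-1/2}\ \text{ if $p$ is slow.}
\end{equation}

We first express the computation monotonically. Each \emph{cell} $(x,t)\in\Z^2$ may hold any subset of a finite set $\Sigma$ of symbols. A \emph{clause} has a conclusion $\sigma\in\Sigma$ and a set of premises $(\sigma',c)\in\Sigma\times\{1,2,3\}$. It adds $\sigma$ to the cell $(x,t)$ whenever, for every premise, $(x+c,t-1)$ holds $\sigma'$.

\begin{lemma}\label{le:machine}
There are a finite set of clauses, symbols $\sS,\sO,\sF\in\Sigma$, and cells $c_t\in\Z\times\{t\}$ for $t\geq1$, with the following properties.
\begin{enumerate}
\item The symbol $\sO$ is not a conclusion, and every clause has a premise whose symbol is not $\sO$.
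\item An $\sF$ at $(x,t)$ produces an $\sF$ at $(x-1,t+1)$.
\item Start with one $\sS$, at $(0,0)$, and with $\sO$ in an arbitrary set of cells. Call $t$ a \emph{hit} if $t\in G$ and $c_t$ holds $\sO$. If there are fewer than $2a$ hits, then $\sF$ is never produced. If there are $2a$ hits before time $t$, then $\sF$ is produced at $(-4t,2t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent tape position $x$ at time $t$ by the cell $(x-2t,t)$. A clause can then read positions $x-1$, $x$ and $x+1$ at time $t-1$. Use the standard space-time diagram, whose symbols are tape letters, pairs of a state and a letter, and two end markers. At time $t\geq1$ the markers are at positions $\pm t$, and each is read as a blank with a blank beyond it. The symbol $\sS$ produces the three symbols at time $1$, which encode the initial configuration. Each later symbol of the diagram is determined by those present in the three cells that it can read, and we include the corresponding clauses. Let $c_t$ be the cell of the head at time $t$.

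Add flags $\sF_0,\dots,\sF_{2a}$, and put $\sF:=\sF_{2a}$. Each flag is copied from position $x$ to positions $x-1$, $x$ and $x+1$ at the next time. In the same three positions, $\sS$ produces $\sF_0$, and a cell holding $\sF_i$ (with $i<2a$), $\sO$ and a listening head produces $\sF_{i+1}$. A flag, once produced, always covers the head, so the highest flag counts the hits, up to $2a$. A flag present at time $t$ covers position $0$ at time $2t$.
\end{proof}

\subsection{The update rules}

A set $S$ is \emph{Sidon modulo $M$} if $|S\cap(S+j)|\leq1$ in $\Z/M\Z$ for every $j\not\equiv0$. Give $\sO$ weight $1$, give $\sS$ weight $a$, and give every other symbol weight $2a$. Let $g$ be the total weight, and put
\[
S:=\{k2^i:1\leq i\leq g\}\qquad\text{and}\qquad M:=k2^{g+2}.
\]
Then $S$ is Sidon modulo $M$. Partition it into sets $S_\sigma$, one for each $\sigma\in\Sigma$, whose sizes are the weights. Similarly, the set $\{2^i:1\leq i\leq2b\}$ is Sidon modulo $N:=2^{2b+2}$. Partition it into $P=\{\xi_1,\dots,\xi_b\}$ and $Q=\{\eta_1,\dots,\eta_b\}$.

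From now on rows are horizontal lines. For $r\in\Z/N\Z$, \emph{sheet $r$} is the set of sites whose first coordinate is $r$ modulo $N$. It is a copy of $\Z^2$ with basis $e_1:=(N,0)$ and $e_2:=(0,1)$. We use the following terms.
\begin{itemize}
\item A \emph{track} is the intersection of a sheet with a row.
\item A \emph{token} is a set of $k$ consecutive sites of a track, and a \emph{run} is a set of $M$ consecutive sites of a track. Let $L(z):=\{z-e_1,\dots,z-Me_1\}$.
\item The \emph{copy of $\sigma$ at $z$} is $\{z+se_1:s\in S_\sigma\}$. An \emph{alarm} is a copy of $\sF$. Every run contains a token and an alarm.
\item Write $z_i:=z+(\xi_i,0)$ and $z^i:=z+(\eta_i,0)$. The \emph{frame} at $z$ is $\Pi(z):=\bigcup_{i=1}^bL(z_i)$. If $z$ is in sheet $j$, then this frame has \emph{type} $j$ and \emph{occupies} the sheets in $P+j$.
\end{itemize}

\begin{definition}
The family $\U$ consists of the rules that perform the following updates, for all $z\in\Z^2$ and $1\leq i\leq b$.
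\begin{enumerate}
\item[(H)] The site $z_i$ becomes infected if the run $L(z_i)$, one of the sites $z_i\pm e_2$, and one of the frames $\Pi(z)$ and $\Pi(z-e_2)$ are infected.
\item[(V)] Each of $z_i-e_1,\dots,z_i-2Me_1$ becomes infected if the frame $\Pi(z-e_2)$, the alarm at $z^i-e_2$, and the token $\{z_i-(2M+s)e_1:1\leq s\leq k\}$ are infected. We call this \emph{the token of $z_i$}.
\item[(C)] For each clause, each site of the copy of its conclusion at $z^i$ becomes infected if $\Pi(z)$ is infected and, for every premise $(\sigma',c)$, so is the copy of $\sigma'$ at $z^i+cMe_1-e_2$.
\end{enumerate}
\end{definition}

For given $z$ and $i$, all the sites mentioned lie within horizontal distance $\kappa:=6MN$ of one another. In (C), the premises lie in the sheet of the site being infected, in the row below it, and strictly to its right.

\begin{lemma}
The family $\U$ is critical and unbalanced, and has difficulty $1$.
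\end{lemma}

\begin{proof}
Every rule contains a site of the negative horizontal axis, and a site with non-negative first coordinate. So the closed left semicircle and $(1,0)$ are stable. The rules (H) that use $\Pi(z)$ consist of part of the negative horizontal axis and one of $(0,\pm1)$. They show that all other directions are unstable, and that $(1,0)$ has difficulty $1$. The directions $(0,\pm1)$ have infinite difficulty, and every closed semicircle contains one of them.
\end{proof}

Thus $\phi=\phi(p)=p^{-1}(\log1/p)^2$. Note that rectangles with sides parallel to the axes are closed.

\section{The lower bound at slow densities}\label{se:lower}

\begin{theorem}\label{th:lower}
There is $\lambda_2=(1-O(1/k))abk$ such that the following holds with high probability as $p\to0$ through slow values. If $n:=\lfloor e^{\lambda_2\phi}\rfloor$, then $\tau>n$ on $\Z^2$, and $[A]\neq\Z_n^2$ on the torus.
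\end{theorem}

Let $p$ be slow and small, and put
\[
h:=\bigg\lfloor\frac{2a-15}{p}\log\frac1p\bigg\rfloor,\qquad W:=p^{-(2a-8)}\qquad\text{and}\qquad\Lambda:=10\kappa h.
\]
Until the proof of the theorem, $R$ is a fixed rectangle of width at most $3W$ and height at most $3h$, and the process starts from $A\cap R$. All distances in this section are horizontal. An infected site is \emph{new} if it is not in $A$.

\subsection{Witnesses and barriers}

We first show that alarms occur only near certain rare subsets of $A$.

\begin{definition}
A \emph{witness} is a subset of $R$, contained in one sheet and of width at most $2\Lambda$, that consists of one of the following:
\begin{enumerate}[label=(W\arabic*)]
\item all but one of the sites of a copy of a symbol other than $\sS$ and $\sO$;
\item the union of $a-1$ sites from each of two distinct copies of $\sS$;
\item a copy of $\sS$, at $z$ say, and the copies of $\sO$ at $z+xMe_1+te_2$ for $2a$ of the cells $c_t=(x,t)$ with $t\in G$.
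\end{enumerate}
\end{definition}

A token meets a copy of a symbol in at most one site, so it meets a witness in at most two. Two distinct copies of $\sS$ share at most one site. By \eqref{eq:G}, summing over all witnesses gives
\begin{equation}\label{eq:wit}
\sum_Zp^{|Z|}\leq O(Wh)\Big(p^{2a-1}+\Lambda hp^{2a-3}+p^{a}\big(p^{-1/2}\cdot p\big)^{2a}\Big)\leq p.
\end{equation}

Let $A^*$ be the closure of $A\cap R$, within $R$, under the updates (C) with the frame requirement removed. This process acts on each sheet separately, and each of its steps moves up one row.

\begin{lemma}\label{le:clean}
Every alarm contained in $A^*$ is within distance $\Lambda$ of a witness contained in $A$.
\end{lemma}

\begin{proof}
The alarm is generated by the set $A'$ of sites of $A\cap R$ that lie in its sheet and within distance $\Lambda/2$ of it. Suppose that $A'$ contains no witness of the form (W1) or (W2). By Lemma~\ref{le:machine}(i), $A'$ contains a copy of some symbol other than $\sO$. This must be a copy of $\sS$, at $z$ say. Every other copy of a symbol different from $\sO$ has at least two sites outside $A'$.

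Call the copies at $z+xMe_1+te_2$, for $x,t\in\Z$, \emph{aligned}, and identify them with symbols in the cell $(x,t)$. Aligned copies are pairwise disjoint. By the Sidon property, any other copy meets their union in at most one site. Let $\mathcal D$ be the set of aligned copies obtained by applying the clauses to the $\sS$ at $z$ and the aligned copies of $\sO$ in $A'$, including these initial copies.

We claim that every site generated from $A'$ lies in a member of $\mathcal D$. As long as this holds, every completely infected copy of a symbol other than $\sO$ is aligned, and every completely infected aligned copy belongs to $\mathcal D$. So the next clause to be used has one aligned premise, and hence all its premises are aligned. They belong to $\mathcal D$, and therefore so does its conclusion. This proves the claim.

In particular the alarm belongs to $\mathcal D$. By Lemma~\ref{le:machine}(iii), $A'$ contains a witness of the form (W3).
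\end{proof}

Given a set $Y$ of rows of $R$, a \emph{$Y$-barrier} is a column with no site of $A^*$ in these rows. Put
\[
w(Y):=\big\lceil p^{-4}(1-p)^{-|Y|}\big\rceil.
\]
Let $\mathcal E$ be the event that, for every $Y$, every interval of $w(Y)$ columns contains a $Y$-barrier in each sheet.

\begin{lemma}\label{le:barrier}
$\P_p(\mathcal E^c)\leq\exp(-p^{-2})$.
\end{lemma}

\begin{proof}
A column is a $Y$-barrier if it has no site of $A$ in the rows of $Y$, and the part of $A\cap R$ within distance $\Lambda$ of it contains no copy of a symbol other than $\sO$. The second condition fails with probability $O(\Lambda hp^a)$. By Harris's inequality, both hold with probability at least $(1-p)^{|Y|}/2$. Each interval and each sheet provide $\Omega(w(Y)/\Lambda)$ independent trials, which all fail with probability at most $\exp(-p^{-3+o(1)})$. Columns outside $R$ are always barriers, so it suffices to take a union bound over $2^{3h}p^{-O(1)}$ choices.
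\end{proof}

The next lemma is the key deterministic step. It says that alarms cannot travel far in a sheet that is occupied by frames in few rows.

\begin{lemma}\label{le:local}
Suppose that $\mathcal E$ holds. Perform any sequence of updates, and fix a sheet $r$. Let $Y_0$ be the set of rows that contain an infected frame occupying sheet $r$, and let $Y$ be the set of rows of $R$ in $Y_0+\{-1,0,1,2\}$. Then every infected alarm in sheet $r$ is within distance $2w(Y)$ of a witness contained in $A$.
\end{lemma}

\begin{proof}
Number the rows of $R$ from $0$. Let $x$ be the leftmost column of the alarm, and let $x_0\in[x-w(Y),x]$ be a $Y$-barrier in sheet $r$. Define
\[
\Delta:=\big\{(x',y)\in R:\ x'\equiv r\ (\mathrm{mod}\ N),\ \ x_0\leq x'\leq x+\Lambda-\kappa y\big\}.
\]
This set contains the alarm, and all sites of $R$ in column $x_0$. If $A^*\cap\Delta$ contains an alarm, then we are done by Lemma~\ref{le:clean}. Suppose that it does not, so that it contains no run either. Then some site of $\Delta\setminus A^*$ becomes infected; let $v$ be the first.

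If $v$ is infected by (C), then the premises lie in $\Delta$, and hence in $A^*$. This gives $v\in A^*$, a contradiction.

If $v$ is infected by (H) or (V), then the update uses a frame occupying sheet $r$, in the row of $v$ or the row below. So all the sites that it uses lie in rows of $Y$. None of them lies in column $x_0$, since such a site would belong to $A^*$ by the choice of $v$. In case (H), the update uses a vertical neighbour of $v$, so $v$ is strictly to the right of $x_0$, and the run $L(v)$ ends at or to the right of $x_0$. In case (V), the same is true of the run $L(z_i-e_2)$, which ends at or to the right of $v$. In both cases the run avoids column $x_0$, so it lies entirely to the right of it. It is therefore contained in $\Delta$, and hence in $A^*\cap\Delta$. This is again a contradiction.
\end{proof}

Choose a maximal collection $\mathcal Z$ of witnesses that are contained in $A$ and are at pairwise distances greater than $\kappa$. Every witness contained in $A$ is within distance $\kappa$ of a member of $\mathcal Z$.

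\subsection{Crossing a rectangle}

Call two sites \emph{adjacent} if they differ by at most $\kappa$ horizontally and at most $1$ vertically. Connectedness refers to this relation.

\begin{lemma}\label{le:wide}
If $R$ has height at most $h+2$, then the probability that $[A\cap R]\setminus A$ contains a connected set of width greater than $W$ is at most $2\exp(-p^{-2})$.
\end{lemma}

\begin{proof}
Here $w(Y)=O(p^{-(2a-11)})=O(p^3W)$ for every $Y$. Every update uses a frame, and so an alarm. On $\mathcal E$, Lemma~\ref{le:local} therefore places every new site within distance $O(p^3W)$ of a member of $\mathcal Z$. A connected set of width greater than $W$ then requires $|\mathcal Z|=\Omega(p^{-3})$. But $\P_p(|\mathcal Z|\geq l)\leq p^l$ for every $l$, by \eqref{eq:wit}.
\end{proof}

\begin{lemma}\label{le:tall}
The probability that $[A\cap R]\setminus A$ meets more than $h$ rows is at most
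\[
\exp\big(-(2-O(1/k))abk\phi\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal E'$ be the event that at most $h/m$ rows contain a frame that lies in $A\cap R$. A frame has $bM$ sites, and $M\geq2^a$, so
\[
\P_p(\mathcal E'^{\,c})\leq2^{3h}\big(3Wp^{bM}\big)^{h/m}\leq p^{bkh}.
\]
Suppose that $\mathcal E$ and $\mathcal E'$ hold, and that more than $h$ rows contain new sites. We shall find almost $bh$ tokens in $A$, all close to members of $\mathcal Z$.

\smallskip\noindent\emph{Stopping the process.} Consider the rows that eventually contain an infected frame. If such a row lies directly above one that never does, then it contains a frame lying in $A$, since its first update (if there is one) needs such a frame. So these rows form at most $h/m$ intervals. Every new site lies in one of these rows or directly above one. Hence there are at least $(1-1/m)h$ of them.

Perform the updates one at a time, and let $\nu_y$ be the current number of types of infected frames in row $y$. The sum $\sum_y\min\{\nu_y,m\}$ is initially at most $h$, and it grows by at most $m$ at each update. We may therefore stop at a moment when
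\begin{equation}\label{eq:stop}
(1-1/m)h\leq\sum_y\min\{\nu_y,m\}\leq h.
\end{equation}
The rest of the proof refers to the stopped process.

\smallskip\noindent\emph{Thick sheets.} Call a sheet \emph{thick} if it is occupied by infected frames in more than $2h/m$ rows, and \emph{thin} otherwise. For a thin sheet, the set $Y$ in Lemma~\ref{le:local} has size at most $8h/m$, and so $w(Y)\leq p^{-5}$.

Call $(y,j)$ a \emph{light pair} if $\nu_y<m$ and row $y$ contains an infected frame of type $j$; we say that it occupies the sheets in $P+j$. By \eqref{eq:stop}, there are at most $h$ light pairs, and at most $h/m$ rows with $\nu_y\geq m$. So every thick sheet is occupied by more than $h/m$ light pairs.

Fix a type $j$. By the Sidon property, a light pair occupies at most one sheet in $Q+j$. Hence at most $m$ sheets in $Q+j$ are thick. Say that the type $j$ is thick if every sheet in $P+j$ is thick. A light pair of another type occupies at most one sheet in $P+j$. So, if $j$ is thick and there are $l$ light pairs of type $j$, then $bh/m\leq h+bl$, and thus $l\geq h/(2m)$. It follows that there are at most $2m$ thick types. The set
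\[
\Phi:=\big\{\xi_i+j:\text{ the type $j$ and the sheet $\eta_i+j$ are both thick}\big\}
\]
therefore consists of at most $2m^2$ sheets.

\smallskip\noindent\emph{Finding tokens.} In row $y$, list the types $j_1,j_2,\dots$ in the order in which their first frames became infected, breaking ties arbitrarily. For each $l\leq\min\{\nu_y,m\}$, select the tracks of row $y$ whose sheets lie in
\[
(P+j_l)\setminus\Big(\Phi\cup\bigcup_{l'<l}\big((P\cup Q)+j_{l'}\big)\Big).
\]
These sets of sheets are disjoint, and by the Sidon property each has at least $b-3m^2$ elements. By \eqref{eq:stop}, the number of selected tracks is at least
\[
U:=\big\lceil(b-3m^2)(1-1/m)h\big\rceil.
\]

We claim that every selected track contains a token that lies in $A$ and is within distance $3p^{-5}$ of a member of $\mathcal Z$. Consider the moment at which the first frame of type $j_l$ in row $y$ became infected. The track then contained an infected run. It had received no update (C), because all such updates in row $y$ had been in sheets of $Q+j_{l'}$ with $l'<l$.

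If the track had no new site, or if its first new site came from (H), then it contains a run lying in $A$. This run contains both a token and a witness, as required. Otherwise the first new site came from (V), with some index $i$ and a frame of some type $j$. The token used lies in the same track, so it is contained in $A$. Since $\xi_i+j\notin\Phi$, one of the sheets in $(P+j)\cup\{\eta_i+j\}$ is thin. The update uses an alarm in each of these sheets, so the claim follows from Lemma~\ref{le:local}.

\smallskip\noindent\emph{The union bound.} Thus, for some $1\leq l\leq U$, the set $A$ contains $l$ witnesses at pairwise distances greater than $\kappa$, and $U$ tokens in distinct tracks, each within distance $3p^{-5}$ of one of the witnesses. Given the witnesses, there are $O(hUp^{-5})\leq p^{-8}$ choices for each token. A token meets at most one of the witnesses, so at least $k-2$ of its sites lie outside them. By \eqref{eq:wit}, the probability that such a configuration exists is at most
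\[
\sum_{l\geq1}p^l\big(p^{-8}\cdot p^{k-2}\big)^U\leq p^{(k-10)U}=\exp\big(-(2-O(1/k))abk\phi\big).
\]
The bounds on the probabilities that $\mathcal E$ and $\mathcal E'$ fail are smaller than this.
\end{proof}

\subsection{Proof of Theorem~\ref{th:lower}}

It remains to find a rectangle of the right size, which we do by the argument of Aizenman and Lebowitz~\cite{AL}.

\begin{proof}[Proof of Theorem~\ref{th:lower}]
On $\Z^2$, if $\tau\leq n$, then the origin is in the closure of $A\cap[-\kappa n,\kappa n]^2$. Run the process from this set, or on the torus, one update at a time. A connected component of the set of new sites is infected by the sites of $A$ adjacent to it.

Suppose that some component acquires height greater than $h$ or width greater than $W$. The first to do so has height at most $2h+1$ and width at most $2W+2\kappa+1$. The smallest rectangle containing it and all adjacent sites then satisfies the event of Lemma~\ref{le:tall} or of Lemma~\ref{le:wide}. There are $n^2p^{-O(1)}$ possible rectangles, so this has probability $o(1)$ for a suitable $\lambda_2=(1-O(1/k))abk$.

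Suppose instead that no component becomes so large, and that the origin is infected. Then either $\0\in A$, or the first update in the component of the origin uses a frame contained in $A\cap([-2W,2W]\times[-2h,2h])$. This has probability at most $p+O(Whp^{bM})=o(1)$.
\end{proof}

\section{The upper bound at fast densities}\label{se:upper}

\begin{theorem}\label{th:upper}
Let $\lambda_1:=bk(a+k+6)/2$. The following holds with high probability as $p\to0$ through fast values. If $n:=N\lceil e^{\lambda_1\phi}\rceil$, then $\tau\leq np^{-O(1)}$ on $\Z^2$, and $[A]=\Z_n^2$ on the torus.
\end{theorem}

Let $p$ be fast and small, and fix $j\in\Z$. In this section the \emph{point} $(x,y)$ is the site $z=(j,0)+xe_1+ye_2$, and it is \emph{full} if $z_1,\dots,z_b$ are all infected. Thus $\Pi(z)$ is infected exactly when the $M$ points to the left of $z$ are full. The rules give two ways to grow.
\begin{enumerate}[label=(G\arabic*)]
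\item Let $I$ be a vertical segment of points, and suppose that the $M$ points to the left of each of them are full. If for each $i$ there is $z\in I$ with $z_i\in A$, then $I$ becomes full, by (H).
\item Let $[x-M,x']\times\{y\}$ be full, where $x\leq x'$. Suppose that the alarm at $(x,y)^i$ and the token of $(x,y+1)_i$ are infected. Then $z_i$ becomes infected for all $z\in[x-2M,x']\times\{y+1\}$, by (V) followed by (H).
\end{enumerate}
Let $B(H)$ be the set of points $[-M,0]\times[0,H]$. A droplet can be started by planting one alarm for each $i$ and placing tokens along its path.

\begin{lemma}\label{le:plant}
For each $H\geq1$ there is a set of $bkH+O(1)$ sites, all within distance $O(H)$ of $B(H)$, in whose closure $B(H)$ is full.
\end{lemma}

\begin{proof}
Take the sites that make $[-M,0]\times\{0\}$ full. For each $i$, add the alarm at $(0,0)^i$ and the tokens of $(-My,y+1)_i$ for $0\leq y<H$. Suppose inductively that $[-M(y+1),0]\times\{y\}$ is full and that the alarms at $(-My,y)^i$ are infected. By (G2), $[-M(y+2),0]\times\{y+1\}$ becomes full. By (C) and Lemma~\ref{le:machine}(ii), the alarms at $(-M(y+1),y+1)^i$ then become infected.
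\end{proof}

Once the droplet is tall enough, the machine supplies the alarms. Put $\ell:=p^{-(a+k+3)}$.

\begin{lemma}\label{le:launch}
Let $H\geq4/p$. There is an increasing event, depending on the sites within distance $O(\ell)$ of $B(H)$ and failing with probability at most $b\ell e^{-pH}+\exp(-cp^{-2})$, on which the following holds. If $B(H)$ is full, then these sites of $A$ make both $[-M,\ell]\times[0,H]$ and $B(H+1)+(\ell,0)$ full.
\end{lemma}

\begin{proof}
By (G1), the rectangle $[-M,\ell]\times[0,H]$ becomes full except with probability at most $b\ell e^{-pH}$. The frames required by (C) are then present at all points of $[0,\ell]\times[0,H]$.

Fix $i$. Say that $x\in[\ell/4,\ell/2]$ is \emph{good} if $A$ contains
\begin{itemize}
\item the copy of $\sS$ at $(x+8M/p,H-4/p)^i$,
\item copies of $\sO$ that give the computation started there at least $2a$ hits in $[1/p,2/p)$, and
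\item the token of $(x,H+1)_i$.
\end{itemize}
By \eqref{eq:G}, the number of these hits is binomial with parameters $1/p$ and $p$. So $x$ is good with probability $\Omega(p^{a+k})$. This event depends on $O(1/p)$ consecutive columns, and hence there are $\Omega(p\ell)$ independent trials. Thus there is a good $x$ for every $i$, except with probability at most $\exp(-cp^{-2})$.

If $x$ is good, then (C) and Lemma~\ref{le:machine}(iii), with $t=2/p$, produce the alarm at $(x,H)^i$. By (G2), applied for each $i$, the set $[\ell/2,\ell]\times\{H+1\}$ becomes full.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Put $H_0:=\lceil(a+k+5)p^{-1}\log(1/p)\rceil$ and $B^*:=B(p^{-3})$. Apply Lemma~\ref{le:plant} with $H=H_0$, and then Lemma~\ref{le:launch} successively for $H_0\leq H<p^{-3}$. The failure probabilities in the latter sum to $O(p)$. By Harris's inequality, any given translate of $B^*$ is therefore made full by the sites of $A$ within distance $p^{-O(1)}$ of it with probability at least
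\[
\pi:=p^{bkH_0+O(1)}=\exp\big(-(bk(a+k+5)+o(1))\phi\big).
\]
Note that $n^2\pi p^C\to\infty$ for every constant $C$.

For $H=p^{-3}$, the event of Lemma~\ref{le:launch} fails with probability $\exp(-\Omega(p^{-2}))$. So with high probability it holds for every translate of $B^*$ within distance $n^2$ of the origin. Each such translate, once full, makes its translates by $(\ell,0)$ and $(\ell,1)$ full. By Lemma~\ref{le:finite}, this takes time $p^{-O(1)}$.

Among the sets $B^*-(x\ell,y)$ with $0\leq y\leq x\leq n$, we can choose $n^2p^{O(1)}$ that give independent trials, each with success probability at least $\pi$. With high probability one of them succeeds, and then $B^*$ is full by time $np^{-O(1)}$. Taking $j=-\xi_1$ shows that the origin is infected by this time.

On the torus, sheets are well defined because $N$ divides $n$. With high probability, for every type $j$, some translate of $B^*$ becomes full and the event of Lemma~\ref{le:launch} holds for every translate. Steps of $(\ell,1)$ then reach every row, and steps of $(\ell,0)$ fill each row reached. So every point of every type becomes full, and $[A]=\Z_n^2$.
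\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:osc}]
By Theorems~\ref{th:lower} and~\ref{th:upper},
\[
\limsup_{p\to0}\lambda(p)\geq\lambda_2\qquad\text{and}\qquad\liminf_{p\to0}\lambda(p)\leq\lambda_1.
\]
If $\log n=(\lambda_i+o(1))\phi(p)$, then $p\log n/(\log\log n)^2\to\lambda_i$. So the same two bounds hold for the normalized critical probability. Since $a=k^2$, we have $\lambda_2/\lambda_1=2-O(1/k)$, and it remains to take $k$ large.
\end{proof}

\section{Open problems}\label{se:open}

{\bf Balanced families.} Our construction uses the fact that a critical droplet of an unbalanced family can be much wider than it is tall, so that it has room for many computations that do not interfere. Balanced droplets do not have this shape. Does $\lambda(p)$ converge for every balanced family? By Theorem~\ref{th:conc}, it is enough to settle this for the median of $\tau$. It would also be good to find natural conditions that force convergence in the unbalanced case; the families whose rules lie on the axes, proposed in~\cite{Duarte}, are a first test.

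{\bf The size of the oscillations.} Can the ratio of $\limsup\lambda(p)$ to $\liminf\lambda(p)$ be arbitrarily large? The factor $2$ in Theorem~\ref{th:osc} arises because we lose control of the computation as soon as two copies of it are superposed.

{\bf Fluctuations.} The error terms in Theorem~\ref{th:conc} are unlikely to be optimal, and in the balanced case the proof gives no rate. Is $\log\tau-\log T_{1/2}$ tight as $p\to0$, for every critical family?

\end{document}
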